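\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\title[Restriction estimates for $p>3$]{Restriction estimates in the range $p>3$ for surfaces with negative Gaussian curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\D{\mathbb{D}}
\def\T{\mathbb{T}}
\def\mc{\mathcal}
\def\ep{\epsilon}
\def\ts{\widetilde{\sigma}}
\def\Neg{\mathrm{Neg}}
\def\Capa{\mathrm{Cap}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\begin{abstract}
We prove that the Fourier extension operator of every smooth surface in $\R^3$ with negative Gaussian curvature maps $L^q$ to $L^p$ whenever $p>3$ and $p>2q'$. For real analytic surfaces and surfaces of finite type we also obtain the scaling line $p=2q'$, and hence the whole of Stein's conjecture. The proof uses the geometric propagation theorem of OpenAI.
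\end{abstract}

\maketitle

\section{Introduction}

Let $h$ be a smooth real function on a neighborhood of $[-1,1]^2$. The extension operator of the graph of $h$ is
\[
E_hf(x,t)=\int f(\xi)\,e\big(x\cdot\xi+th(\xi)\big)\,d\xi,\qquad (x,t)\in\R^2\times\R,
\]
where $e(s)=e^{2\pi is}$ and $f$ is supported in $[-1,1]^2$. Stein's restriction conjecture predicts that, if $\det D^2h$ has no zeros, then
\begin{equation}\label{ext}
\|E_hf\|_{L^p(\R^3)}\le C_{h,p,q}\|f\|_{L^q([-1,1]^2)}
\end{equation}
holds exactly when $p>3$ and $p\ge 2q'$, with $q'=q/(q-1)$. Both conditions are known to be necessary. For $p\ge4$ they are sufficient, by the Tomas--Stein theorem.

When the curvature is positive, Tao \cite{T03} proved \eqref{ext} for $p>10/3$, Guth \cite{G} for $p>3.25$ (with $q=\infty$), and Wang and Wu \cite{WW} for $p>22/7$. Two recent manuscripts of OpenAI \cite{O1,O2} reach $p>3$. They rest on a new geometric theorem about lines in $\R^3$, which we recall as Theorem \ref{geo}.

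When the curvature is negative, the best understood surface is the hyperbolic paraboloid $h=\xi_1\xi_2$. For it, Lee \cite{L} and Vargas \cite{V} obtained $p>10/3$, Cho and Lee \cite{CL} obtained $p>3.25$, Stovall \cite{St} reached the scaling line $p=2q'$, and Demeter and Wu \cite{DW} obtained $p>22/7$. Temur \cite{Te} has now deduced the whole conjectured range for this surface from \cite{O1} and \cite{DW}.

For general surfaces with negative curvature, Guo and Oh \cite{GO} and Buschenhenke, M\"uller and Vargas \cite{BMV} proved \eqref{ext} for $p>3.25$ and $p>2q'$. The best range so far is $p>22/7$, due to Guo, Liu and Xi \cite{GLX}. In that range Craig and Stovall \cite{CS} obtained the scaling line under a finite type or polynomial hypothesis.

In this paper we lower the exponent to the conjectured value $3$.

\begin{thm}\label{main}
Let $h$ be smooth, with $\det D^2h<0$ on $[-1,1]^2$. Then \eqref{ext} holds for all $p>3$ and $p>2q'$.
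\end{thm}

Together with \cite{O2}, this gives the $L^p\to L^p$ estimate, $p>3$, for every compact smooth surface in $\R^3$ with non-vanishing Gaussian curvature.

We say that $h$ is of \emph{finite type} if for every $\xi\in[-1,1]^2$ and every unit vector $n$ there is $j\ge2$ with $\partial_n^jh(\xi)\neq0$.

\begin{thm}\label{end}
Suppose in addition that $h$ is real analytic or of finite type. Then \eqref{ext} holds if and only if $p>3$ and $p\ge2q'$.
\end{thm}

We do not settle the line $p=2q'$, $3<p<4$, for the remaining smooth surfaces; see Remark \ref{rough}. Both theorems depend on Theorem \ref{geo}, which we quote from the manuscript \cite{O1} and do not reprove. The other results that we use are classical.

Here is why the argument for the hyperbolic paraboloid does not carry over. On a saddle one has to work with long thin frequency rectangles, whose wave packets are planks. For $h=\xi_1\xi_2$ these rectangles are parallel to the axes. For $h=\xi_1\xi_2+\xi_1^3$ the rectangles of dimensions $a\times a^2$ turn as one moves along the surface, and rescaling one of them reproduces the cubic term at full strength. The geometric theorem bounds the number of planks through a \emph{typical} point of a cross-section. This is enough for parallel planks, whose multiplicity is essentially constant across a cross-section. It is not enough for planks that cross each other.

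The main new ingredient is the incidence argument of Section \ref{sec:inc}. We thicken each plank in its thin direction until neighboring planks are parallel (Lemma \ref{classes}). Thickening destroys the tree structure of the planks. However, it can only move branching from the space variables to the time variable (Lemma \ref{branch}), and time branching counts twice in the geometric theorem. The analytic part is an iterated weighted $L^2$ inequality (Proposition \ref{step}). It uses a short description of sets without good pairs (Lemma \ref{cover}), which plays the role of the bad pair lemma in \cite{GO}. The scaling line comes from an inverse theorem for large level sets (Lemma \ref{inverse}).

Several ideas are borrowed. The elliptic capacity, and the combination of second and fourth moments along paths of wave packets, are from \cite{O1}. Choosing the frequency rectangles step by step, starting from the unit scale, is from \cite{Te}. The proof of Proposition \ref{bil} follows the iteration of Demeter and Wu \cite{DW}, whose approach was extended to general surfaces in \cite{GLX}. The passage from refined decoupling to weighted $L^2$ bounds is due to Carbery, Iliopoulou and Wang \cite{CIW}. We also use the broad-narrow method \cite{BG}, flat sets as in \cite{GMO}, and Tao's sparse coverings \cite{T99}.

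\medskip

{\bf Notation:} $\D$ is the closed unit disc in $\R^2$, and $z=(x,t)$. We write $A\lesssim B$ if $A\le CB$, and $A\simeq B$ if also $B\lesssim A$. Constants may depend on the small parameters $\ep,\eta,\delta$ and on the degree $d$, but not on the scale. In exponents of the form $C\ep$ the constant is absolute. For a symmetric convex set $\tau$, $C\tau$ is its dilate about its center. Two centered convex sets are \emph{comparable} if each lies in a bounded dilate of the other. We write $\partial_n$ for the derivative in the direction $n$, $n^\perp$ for the rotation of $n$ by a right angle, $|\nu|$ for the mass of a measure $\nu$, and $t_I$ for the left endpoint of an interval $I$.

\section{Reduction to polynomial surfaces}

Theorem \ref{main} will follow from a weighted estimate for polynomials. The reduction by Taylor expansion is as in \cite{GO}.

\begin{thm}\label{poly}
Let $0<\ep<10^{-2}$, $d\ge3$, $A_0\ge1$, $R\ge2$, and
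\begin{equation}\label{phi}
\phi(\xi)=\xi_1\xi_2+\sum_{3\le|\beta|\le d}a_\beta\xi^\beta,\qquad |a_\beta|\le A_0R^{-2\ep(|\beta|-2)}.
\end{equation}
For every $f$ supported in $\D$ and every union $X\subset[0,R)^3$ of lattice unit cubes,
\[
\int_X|E_\phi f|^2\le C_{\ep,d,A_0}R^{C\ep}|X|^{1/3}\|f\|_2^{4/3}\|f\|_\infty^{2/3}.
\]
\end{thm}

For large $R$, on the disc $R^\ep\D$ we have
\begin{equation}\label{phi2}
|D^2(\phi-\xi_1\xi_2)|\le 1/100,\qquad |D^3\phi|\le R^{-\ep}.
\end{equation}
In particular $\nabla\phi$ is bi-Lipschitz there.

We need a uniform version of Tao's epsilon removal argument. The following covering lemma will be used again in Section \ref{sec:end}.

\begin{lem}\label{sparse}
Let $N\ge2$, and let $\rho_0,\dots,\rho_k>0$ satisfy $\rho_{i+1}\ge3\rho_i$. A set of at most $N$ points in a pseudometric space splits into $O(kN^{1/k}\log N)$ families with the following property. For some $i<k$, the family is a union of clusters, which lie in balls of radius $\rho_i$ with $\rho_{i+1}$-separated centers.
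\end{lem}

\begin{proof}
Pick a point $z$. For some $i<k$, the ball $B(z,\rho_{i+1})$ contains at most $N^{1/k}$ times as many points as $B(z,\rho_i)$. Make the points of the smaller ball a cluster, set aside the other points of the larger ball, and continue with the points outside. In the end a fraction at least $N^{-1/k}$ of the points lies in clusters, and the clusters with a given $i$ form a family. Repeat with the points set aside.
\end{proof}

\begin{prop}\label{level}
Let $h$ be smooth on $3\D$ with $\det D^2h\le-c_0<0$. If $|f|\le1_{\D}$, then for all $\lambda,\ep>0$,
\[
|\{|E_hf|>\lambda\}|\le C\lambda^{-3-\ep}\|f\|_2^2 .
\]
The constant depends only on $\ep$, $c_0$ and bounds for finitely many derivatives of $h$.
\end{prop}

\begin{proof}[Proof of Proposition \ref{level} assuming Theorem \ref{poly}]
Apply Theorem \ref{poly} to the union of the cubes $Q$ with $\|E_\phi f\|_{L^2(Q)}\ge\lambda$, and sum over dyadic $\lambda\ge R^{-2}\|f\|_2$. Since $E_\phi f$ has bounded frequencies, and translating it amounts to modulating $f$, we get
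\[
\int_{B_R}|E_\phi f|^3\lesssim R^{C\ep}\|f\|_2^2\|f\|_\infty
\]
for every ball $B_R$ of radius $R$.

Now cover $2\D$ by $O(R^{4\ep})$ ellipses $\xi_0+R^{-2\ep}A\D$, where $A^{T}D^2h(\xi_0)A$ is the Hessian of $\xi_1\xi_2$ and $A^{\pm1}$ are bounded. Rescale each one to $\D$ and remove the affine part of the phase. The Taylor polynomial of degree $d=\lceil 2+2/\ep\rceil$ of the new phase has the form \eqref{phi}, and the remainder is $O(R^{-4})$. On a ball of radius $R$ about the origin, the remainder changes the extension by $O(R^{-3}\|f\|_1)$. Hence, for every $\ep'>0$ and every $f$ supported in $2\D$,
\begin{equation}\label{local}
\int_{B_R}|E_hf|^3\lesssim R^{\ep'}\|f\|_2^2\|f\|_\infty .
\end{equation}

We may assume $\lambda\lesssim1$. By the Tomas--Stein theorem, the level set meets at most $N=C\lambda^{-4}$ lattice unit cubes. Apply Lemma \ref{sparse} to their centers, with $\rho_0=N$, $\rho_{i+1}=\rho_i^{10}$, and $k$ so large that there are $O(\lambda^{-\ep/2})$ families. The cubes of one family lie in balls $B(z_j,2\rho)$ with $\rho^{10}$-separated centers, where $N\le\rho\le N^{10^k}$.

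Let $\Psi$ be a Schwartz function with $|\Psi|\ge1$ on $B(0,2)$ and Fourier support in a small ball. Put $F_j=\Psi((\cdot-z_j)/\rho)E_hf$. Then $\widehat{F_j}$ is $O(\rho)$ and is supported within $O(1/\rho)$ of the surface. Slice this neighborhood into vertical translates of the surface. By \eqref{local} and the Minkowski and H\"older inequalities,
\[
\int_{B(z_j,2\rho)}|F_j|^3\lesssim\rho^{\ep'-1}\|F_j\|_2^2 .
\]
The operators $\mc T_j:f\mapsto F_j$, defined with a smooth frequency cutoff, satisfy $\|\mc T_j\|^2\lesssim\rho$ by Plancherel's theorem. The Fourier transform of surface measure decays like $|z|^{-1}$, so $\|\mc T_j\mc T_l^*\|\lesssim\rho^5/|z_j-z_l|\le\rho^{-5}$ for $j\ne l$. Thus $\sum_j\|F_j\|_2^2\lesssim\rho\|f\|_2^2$. Each family therefore contributes $O(\lambda^{-3}\rho^{\ep'}\|f\|_2^2)$ to the measure of the level set. Take $\ep'$ small in terms of $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} assuming Theorem \ref{poly}]
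After a finite partition and a rescaling, Proposition \ref{level} applies. Integrating in $\lambda$ gives $\|E_hf\|_p^p\lesssim|\Omega|$ for $|f|\le1_\Omega$ and every $p>3$. Real interpolation gives the $L^p\to L^p$ bound for every $p>3$. Interpolate this with the $L^1\to L^\infty$ bound and use H\"older's inequality.
\end{proof}

\section{Null segments and good pairs}\label{sec:pairs}

For a phase $\psi$ and an ellipse $\tau=\xi_\tau+A\D$, put
\[
r_\tau=|\det A|^{-1},\qquad U_\tau=-\nabla\psi(\xi_\tau),\qquad \sigma_\tau=r_\tau^{-1}A^{-T}\D,
\]
\[
\psi_\tau(\zeta)=r_\tau\big(\psi(\xi_\tau+A\zeta)-\psi(\xi_\tau)-\nabla\psi(\xi_\tau)\cdot A\zeta\big).
\]
The centered ellipse $\sigma_\tau$ is $A\D$ rotated by a right angle. The passage from $\psi$ to $\psi_\tau$ preserves the Hessian determinant. If $g(\zeta)=f(\xi_\tau+A\zeta)$, then
\begin{equation}\label{rescale}
|E_\psi f(z)|=r_\tau^{-1}|E_{\psi_\tau}g(L_\tau z)|,\qquad L_\tau(x,t)=\big(A^T(x-tU_\tau),\,t/r_\tau\big).
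\end{equation}
We write $\|z\|_\tau=|L_\tau z|$. The \emph{plank} of $\tau$ is
\[
\Pi_\tau=\{(x,t):|t|\le r_\tau,\ x-tU_\tau\in r_\tau\sigma_\tau\},
\]
and its volume is $\simeq r_\tau^2$.

For polynomial $\psi$, we call $\tau$ \emph{flat} if the coefficients of $\psi_\tau$ are $O(1)$. Then $-\nabla\psi(C\tau)\subset U_\tau+C'\sigma_\tau$. For flat ellipses $\tau'\subset C\tau$ it follows that
\begin{equation}\label{nest}
\sigma_{\tau'}\subset C'\sigma_\tau,\qquad r_\tau\sigma_\tau\subset C'r_{\tau'}\sigma_{\tau'},\qquad \Pi_\tau\subset C'\Pi_{\tau'}.
\end{equation}
A function $a$ supported in $\tau$ is \emph{adapted} to $\tau$ if the derivatives of order $j$ of $a(\xi_\tau+A\,\cdot)$ are $O_j((\log R)^j)$.

In the rest of this section, $\psi$ is a polynomial of degree at most $d$ with coefficients $O(1)$. We assume that $\det D^2\psi\simeq-1$ and that $\nabla\psi$ is bi-Lipschitz, on a sufficiently large fixed disc. We use the parameters
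\[
S=\lfloor R^\eta\rfloor,\qquad H=S^{\ep^3/2}.
\]

\subsection{Null segments}

At each point $\xi$ there are two \emph{null directions}, the solutions of $\partial_n^2\psi(\xi)=0$. They make an angle $\simeq1$. Every unit vector $n$ is within $O(|\partial_n^2\psi(\xi)|)$ of one of them, up to sign. A segment with direction $n$, possibly of length zero, is a \emph{null segment} if $|\partial_n^2\psi|\lesssim1/H$ on it.

We call $(\xi,\xi')$ a \emph{good pair} if $|\xi-\xi'|\ge H^{-2}$ and the unit vector $v$ perpendicular to $\nabla\psi(\xi)-\nabla\psi(\xi')$ satisfies $|\partial_v^2\psi|\ge H^{-2}$ at both points.

\begin{lem}\label{cover}
Let $Z\subset3\D$ be a set of $O(H^{10})$ points containing no good pair. Then $Z$ lies within $O(1/H)$ of $O(\log H)$ null segments.
\end{lem}

\begin{proof}
Write $\xi\to\xi'$ if $|\xi-\xi'|<H^{-2}$ or $|\partial_v^2\psi(\xi)|<H^{-2}$. Any two points of $Z$ are joined by an arrow in at least one direction. So every subset has a point with arrows to at least half of that subset. Choosing greedily, we find $O(\log H)$ points whose arrows reach all of $Z$.

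If $\xi\to\xi'$, then $|\partial_n\psi(\xi')-\partial_n\psi(\xi)|\lesssim H^{-2}$ for one of the null directions $n$ at $\xi$. Thus it suffices to cover a set of the form
\[
Z_1=\{\xi\in Z:|\partial_n\psi(\xi)-c|\lesssim H^{-2}\}
\]
by the neighborhoods of $O(1)$ null segments.

If two points of $Z_1$ are at distance at least $1/H$, then $v=\pm n+O(1/H)$. The pair is not good, so $|\partial_n^2\psi|\le C_1/H$ at one of the two points. Hence the points of $Z_1$ with $|\partial_n^2\psi|>C_1/H$ form a set of diameter at most $1/H$.

Since $|\nabla\partial_n\psi|\simeq1$, the other points of $Z_1$ are within $O(H^{-2})$ of
\[
\gamma=\{\xi\in4\D:\partial_n\psi(\xi)=c,\ |\partial_n^2\psi(\xi)|\le2C_1/H\}.
\]
This semialgebraic set has $O_d(1)$ connected components. Along $\gamma$, the tangent to the level curve of $\partial_n\psi$ is within $O(1/H)$ of $\pm n$. So each component lies within $O(1/H)$ of a null segment with direction $n$.
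\end{proof}

\begin{lem}\label{mult}
There is a family $\mc N$ of flat ellipses in $C\D$, with $H\lesssim r_\tau\lesssim H^2$, whose dilates by any fixed factor overlap $O(\log H)$ times, and which has the following property. For every $Z$ as in Lemma \ref{cover} there is a function $0\le m\le1$ such that
\begin{itemize}
\item $m=1$ on the $1/H$-neighborhood of $Z$, and $|D^jm|\lesssim(H\log H)^j$;
\item $m$ is a sum of $O(\log^3H)$ functions, each adapted to a member of $\mc N$.
\end{itemize}
\end{lem}

\begin{proof}
For dyadic $\ell$ with $1/H\le\ell\lesssim1$, consider the $\ell\times H^{-1}$ rectangles whose axis is a null segment. They are flat, because the second derivatives of the rescaled phase are $O(\ell)$, $O(1)$ and $O(1/(\ell H))$. Since $\psi$ is a polynomial, the bound $|\partial_n^2\psi|\lesssim1/H$ persists on their bounded dilates. So if such a dilate contains $\xi$, its direction is within $O(1/H)$ of a null direction at $\xi$.

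Sort these rectangles into $O(1)$ groups with nearly constant direction. Two rectangles of the same group and length that intersect are contained in bounded dilates of each other. Choose a maximal disjoint subfamily for each group and each $\ell$. Let $\mc N$ consist of ellipses containing large dilates of the chosen rectangles. For each $\ell$ the overlap is bounded.

Let $I_1,\dots,I_J$ be the segments from Lemma \ref{cover}. Let $s,y$ be coordinates along and across $I_i$. Choose $\chi_i=p_i(s)q_i(y)$, with values in $[0,1]$, equal to $1$ within $C/H$ of $I_i$ and supported within $O(1/H)$ of it. We require that derivatives of order $j$ are $O(H^j)$, and that $p_i$ is locally constant away from the $O(1/H)$-neighborhoods of the endpoints. Put
\[
m=1-\prod_i(1-\chi_i)=\sum_i\chi_i\prod_{j<i}(1-\chi_j).
\]

If the supports of $\chi_i$ and $\chi_j$ meet, the angle between the two segments is either $O(1/H)$ or $\simeq1$. Work on the support of $\chi_i$, in the coordinates of $I_i$. In the first case $|\partial_s^k\partial_y^l\chi_j|\lesssim H^l$, except within $O(1/H)$ of two values of $s$. In the second case $\chi_j$ vanishes, except within $O(1/H)$ of one value of $s$. So there is a set $\Sigma$ of $O(J)$ values, including the endpoints of $I_i$, such that the derivative $\partial_s^k\partial_y^l$ of the $i$-th summand is
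\[
O\big(J^{k+l}(H^{-1}+\mathrm{dist}(s,\Sigma))^{-k}H^l\big).
\]
A Whitney partition in $s$ relative to $\Sigma$ splits this summand into $O(J\log H)$ adapted functions.
\end{proof}

\subsection{Good pairs}

Let $\theta$ range over the discs $\xi_\theta+S^{-1}\D$ with $\xi_\theta\in S^{-1}\Z^2\cap3\D$. In this subsection we identify $\theta$ with its center. Suppose that $F_\theta$ has Fourier support in
\[
\{(\xi,s):|\xi-\xi_\theta|\lesssim S^{-1},\ |s-\psi(\xi)|\lesssim S^{-2}\}.
\]
Suppose also that $u_\theta>0$ satisfies $u_\theta(z+z')\lesssim(1+\|z'\|_\theta)^Lu_\theta(z)$ for some $L$. For a set $\alpha$ of discs put
\[
F_\alpha=\sum_{\theta\in\alpha}F_\theta,\qquad u_\alpha=\sum_{\theta\in\alpha}u_\theta,\qquad \mc E(\alpha)=\sum_{\theta\in\alpha}\int\frac{|F_\theta|^4}{u_\theta}.
\]
The next proposition is a weighted form of bilinear refined decoupling.

\begin{prop}\label{bil}
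Let $\alpha,\alpha'$ lie in two squares of side $H^{-5}$ whose centers form a good pair. Then
\[
\int_{\R^3}\frac{|F_\alpha F_{\alpha'}|^2}{u_\alpha+u_{\alpha'}}\lesssim_L S^{C\ep}\mc E(\alpha\cup\alpha').
\]
\end{prop}

\begin{proof}
Call a weight $w$ \emph{moderate at scale $1/\Delta$} if $w(z+z')\lesssim(1+\Delta|z'|)^Lw(z)$. Suppose that $w$ is such a weight, and that the $\Delta$-neighborhoods of the Fourier supports of functions $G_i$ overlap at most $B$ times. Then
\begin{equation}\label{orth}
\int\Big|\sum_iG_i\Big|^2w\lesssim B\sum_i\int|G_i|^2w .
\end{equation}
This follows from Plancherel's theorem, since $w\simeq w*|\Psi|^2$ for an $L^2$-normalized bump $\Psi$ with Fourier support in $B(0,\Delta)$.

If $\alpha$ has diameter $O(\ell)$ with $\ell\gtrsim1/S$, parabolic rescaling by $\ell$ replaces $S$ by $\ell S$. It preserves the Hessian of $\psi$, and it makes $1/u_\alpha$ moderate at scale $\ell S$.

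Put $k=H^2=S^{\ep^3}$. A \emph{configuration} with parameters $(\ell,r,K)$, where $r\lesssim\ell/K$, consists of two sets $\alpha,\alpha'$, a unit vector $v$, and partitions of $\alpha,\alpha'$ into sets $\beta,\beta'$ of diameter $O(r)$. We require that
\begin{itemize}
\item $\mathrm{dist}(\alpha,\alpha')\simeq\mathrm{diam}(\alpha\cup\alpha')\simeq\ell$;
\item $|\partial_v^2\psi|\gtrsim1/k$ on $\alpha\cup\alpha'$;
\item $|v\cdot(\nabla\psi(\xi)-\nabla\psi(\xi'))|\lesssim\ell/K$ for $\xi\in\alpha$ and $\xi'\in\alpha'$.
\end{itemize}
Its \emph{value} is
\[
\mc J=\int\frac1u\sum_\beta|F_\beta|^2\sum_{\beta'}|F_{\beta'}|^2,\qquad u=u_\alpha+u_{\alpha'}.
\]
At a cost $S^{C\ep}$, we split the original sets into pieces of diameter $cH^{-2}S^{-\ep}$. Each pair of pieces, with the trivial partitions, is a configuration with $K=S^\ep$. So it suffices to bound the values of these configurations.

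If $r<K/S$, each $\beta$ has $O(K^2)$ elements. Then $\mc J\lesssim K^4\mc E(\alpha\cup\alpha')$ by the Cauchy--Schwarz inequality. We claim that if $r\ge K/S$ and $K\ge S^{\ep/2}$, then
\begin{equation}\label{rec}
\mc J\lesssim\mc J_0+k^C\sum_i\mc J_i .
\end{equation}
Here $\mc J_0$ is the value of a configuration with the same sets and parameters $(\ell,r/k,K)$. The $\mc J_i$ are values of configurations with parameters $(\ell_i,r/K,K/k)$, whose sets lie in $\alpha\cup\alpha'$ and overlap $O(k)$ times.

The claim implies the proposition. Each branch of the iteration ends after $O(\ep^{-3})$ steps, so the implicit constants remain bounded. A branch uses the second term of \eqref{rec} at most $2/\ep$ times. Thus $K$ stays above $S^\ep k^{-2/\ep}\ge S^{\ep/2}$, and the total loss is $k^{C/\ep}S^{4\ep}\le S^{C\ep}$.

It remains to prove \eqref{rec}. Put $\Delta=r/K$. Cut each $\beta$ and $\beta'$ into strips $\omega,\omega'$ of width $\Delta$ parallel to $v$. Cut each strip into $O(k)$ pieces $s$ of length $r/k$.

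\emph{Step 1.} Rescale so that $\ell=1$, and fix $\xi\in\beta$ and $\xi'\in\beta'$. The Fourier supports of $F_\beta$ and $F_{\beta'}$ lie within $O(\Delta)$ of the tangent planes at $\xi$ and $\xi'$. Let $(\zeta,\zeta_3)$ and $(\zeta',\zeta_3')$ be points of these supports. Since $\nabla\psi(\xi)-\nabla\psi(\xi')=cv^\perp+O(1/K)$ with $|c|\simeq1$,
\[
\zeta_3+\zeta_3'-\nabla\psi(\xi')\cdot(\zeta+\zeta')=\mathrm{const}+c\,v^\perp\cdot\zeta+O(\Delta).
\]
So the sum of the two points determines $v^\perp\cdot\zeta$ and $v^\perp\cdot\zeta'$ up to $O(\Delta)$. By \eqref{orth},
\[
\mc J\lesssim\sum_{\omega,\omega'}\int|F_\omega F_{\omega'}|^2/u .
\]

\emph{Step 2.} Let $g_\omega=\sum|F_{s_1}F_{s_2}|$, summed over non-adjacent pieces of $\omega$. At each point, either $|F_\omega|^2\lesssim\sum_s|F_s|^2$ or $|F_\omega|^2\lesssim k^2g_\omega$. Hence
\[
|F_\omega F_{\omega'}|^2\lesssim\sum_{s\subset\omega}|F_sF_{\omega'}|^2+\sum_{s'\subset\omega'}|F_\omega F_{s'}|^2+k^4g_\omega g_{\omega'}.
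\]
For fixed $s$, the Fourier supports of the products $F_sF_{s'}$, $s'\subset\omega'$, overlap boundedly, as one sees by projecting to the direction $v$. By \eqref{orth}, the first two terms contribute $O(\mc J_0)$, where $\mc J_0$ uses the partitions into the pieces $s,s'$.

For the third term, let $\omega$ range over the strips of both $\alpha$ and $\alpha'$. Since $u=\sum u_\omega$, the Cauchy--Schwarz inequality gives
\[
\int\frac{(\sum_\omega g_\omega)^2}{u}\le\sum_\omega\int\frac{g_\omega^2}{u_\omega}\lesssim k^2\sum_\omega\sum_{s_1,s_2}\int\frac{|F_{s_1}F_{s_2}|^2}{u_{s_1}+u_{s_2}} .
\]

\emph{Step 3.} Fix non-adjacent $s_1,s_2\subset\omega$, at distance $\ell_i$ with $r/k\lesssim\ell_i\lesssim r$. Cut them into pieces $\beta_1,\beta_2$ of length $\Delta$. After rescaling by $\ell_i$, the Fourier supports lie within $O(\Delta/\ell_i)$ of two $\simeq1$ separated arcs of a plane curve. This curve is the graph of $\psi$ over a line with direction $v$. Its second derivative has constant sign and size $\gtrsim1/k$, because $D^2\psi$ varies by $O(1/K)$ near $\omega$. So the Fourier supports of the products $F_{\beta_1}F_{\beta_2}$ overlap $O(k)$ times. By \eqref{orth}, the last integral is $O(k)$ times the value $\mc J_i$ formed from these partitions of $s_1,s_2$.

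Finally we check that this is a configuration. Let $G$ be the Hessian of $\psi$ at a point of $\omega$, and let $v_i$ be a unit vector perpendicular to $Gv$. For $\xi\in s_1$ and $\xi'\in s_2$ we have $\xi-\xi'=cv+O(\Delta)$. Hence
\[
|v_i\cdot(\nabla\psi(\xi)-\nabla\psi(\xi'))|\lesssim\Delta+\ell_i/K\lesssim\ell_ik/K .
\]
Moreover $\langle Gv_i,v_i\rangle=\det G\,\langle Gv,v\rangle/|Gv|^2$, so $|\partial_{v_i}^2\psi|\gtrsim1/k$ on $s_1\cup s_2$.
\end{proof}

\section{Basic setup: a weighted estimate and trees of planks}

Let $\rho=R^\delta$, where $\delta\ll\eta$. In this section $|f|\le1$. Exponents in $\rho^{C}$ do not depend on $\delta$, and $\Neg$ denotes an error that is $O(R^{-N})$ for any prescribed $N$.

Fix a smooth function $\chi$, equal to $1$ on $\D$ and supported in $2\D$. For a flat ellipse $\tau$ put $\chi_\tau(\xi_\tau+A\zeta)=\chi(\zeta)$. Let $\T(\tau)$ be the tiling of $\R^3$ by the preimages under $L_\tau$ of the lattice unit cubes. The tiles over a given time interval of length $r_\tau$ form a \emph{layer}. The \emph{mass} of a tile $T\in\T(\tau)$ is
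\[
\mathfrak m(T)=r_\tau^{-1}\int_T|E_\psi(f\chi_\tau)|^2 .
\]
By Plancherel's theorem, each layer has total mass $\|f\chi_\tau\|_2^2$.

If $a$ is adapted to $\tau$, then $E_\psi(fa)$ is the convolution of $E_\psi(f\chi_\tau)$ with a normalized kernel that decays rapidly away from $\Pi_\tau$. Hence
\begin{equation}\label{lc}
|E_\psi(fa)(z)|^2\lesssim\rho^Cr_\tau^{-1}\sum_{T\in\T(\tau):\,z\in\rho^{1/2}T}\mathfrak m(T)+\Neg .
\end{equation}

\subsection{One step}

Let $\psi$ be as in Section \ref{sec:pairs}. Let $\mc C$ consist of the discs $\theta$ and the ellipses in $\mc N$. Put $\Lambda_\tau=S^{C\ep}$ for the former and $\Lambda_\tau=1$ for the latter.

Let $\mc Q$ be a set of $R^{O(1)}$ lattice unit cubes. For a tile $T$ define
\[
w(T)=\max\ \min\big(P,(PD)^{1/2}\big).
\]
The maximum is over dyadic $P,D\ge1$ such that there are $P$ unit time intervals, over each of which at least $D$ cubes of $\mc Q$ lie in $\rho T$. If there is no such pair, $w(T)=0$.

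\begin{prop}\label{step}
We have
\[
\sum_{Q\in\mc Q}\int_Q|E_\psi(f\chi)|^2\lesssim\rho^C\sum_{\tau\in\mc C}\Lambda_\tau\sum_{T\in\T(\tau)}w(T)\mathfrak m(T)+\Neg .
\]
\end{prop}

\begin{proof}
Let $\{a_\theta\}$ be a smooth partition of unity subordinate to the discs $\theta$. Put $F=E_\psi(f\chi)$ and $F_\theta=E_\psi(f\chi a_\theta)$. Group the discs, according to their centers, into $O(H^{10})$ squares $\alpha$ of side $H^{-5}$. Define
\[
G_\alpha(x,t)=\int_{|x'|\le H^6}|F_\alpha(x-x',t)|\,dx' .
\]
Fix $z$, and call $\alpha$ \emph{significant} if $G_\alpha(z)\ge c|F(z)|$, where $c$ is a small constant. We call $z$ \emph{broad} if the centers of two significant squares form a good pair, and \emph{narrow} otherwise.

\emph{Narrow points.} Let $m$ be given by Lemma \ref{mult} for the centers of the significant squares. The multiplier $1-m$ annihilates $F_\alpha$ for significant $\alpha$. On any other $F_\alpha$ it acts by convolution in $x$, with a kernel that is $O(H^{-10})$ everywhere and negligible for $|x'|>H^6$. Therefore
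\[
|E_\psi(f\chi(1-m))(z)|\le\tfrac12|F(z)|+\Neg .
\]
By Lemma \ref{mult} and \eqref{lc}, the narrow points contribute at most
\[
\rho^C\sum_{\tau\in\mc N}\sum_{T\in\T(\tau)}\mathfrak m(T)\,r_\tau^{-1}\#\{Q\in\mc Q:Q\subset\rho T\}+\Neg .
\]
The number of cubes is $O(PD\log R)$ for some admissible pair $P,D$. Both $P$ and $D$ are $O(\rho^2r_\tau)$. Hence $PD/r_\tau\lesssim\rho^2\min(P,D)\le\rho^2w(T)$, as required.

\emph{Broad points.} Here $|F|\lesssim\min(G_\alpha,G_{\alpha'})$ for a good pair. Since $H^C\le S^{C\ep}$, we may fix the pair.

Tile $\R^3$ by horizontal $S\times S\times1$ boxes. At a logarithmic cost, we may assume that each box contains either no cubes of $\mc Q$, or between $D$ and $2D$ of them. For $T\in\T(\theta)$, consider the occupied boxes that meet $\rho^{1/2}T$. Let $P(T)$ be the number of their unit time intervals, and let $n(T)$ be the number of cubes in them. Then $n(T)\lesssim\rho DP(T)$. So
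\begin{equation}\label{wT}
\min\big(P(T),n(T)^{1/2}\big)\lesssim\rho\,w(T')\qquad\text{for }T'\in\T(\theta),\ T'\subset C\rho^{1/2}T .
\end{equation}

Take a Schwartz function with compact Fourier support whose integer translates sum to $1$. Composing it with $L_\theta$ gives a decomposition $F_\theta=\sum_{T\in\T(\theta)}F_T$, with Fourier supports as in Proposition \ref{bil}. Let $z_T$ be the center of $T$. Put $W_T=(1+\|\cdot-z_T\|_\theta)^{-L}$ with $L$ large, and $c_T=\sup|F_T|/W_T$. By \eqref{lc},
\begin{equation}\label{cT}
S^2c_T^2\lesssim\rho^C\sum_{T'\subset C\rho^{1/2}T}\mathfrak m(T')+\Neg .
\end{equation}
The tiles with $P(T)=0$ contribute a negligible amount. Call any other tile of type $1$ if $P(T)\le n(T)^{1/2}$, and of type $2$ otherwise. Define $F^i_\theta$, $F^i_\alpha$ and $G^i_\alpha$ using only the tiles of type $i$. Then on $\bigcup\mc Q$,
\[
\min(G_\alpha,G_{\alpha'})^2\lesssim(G^1_\alpha)^2+(G^1_{\alpha'})^2+G^2_\alpha G^2_{\alpha'}+\Neg .
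\]
Translations by $|x'|\le H^6\le S$ preserve the bound $|F_T|\lesssim c_TW_T$. So, at a cost $H^C$, it suffices to estimate $F^i_\alpha$ in place of $G^i_\alpha$, using only this bound and the Fourier supports.

For type $1$, at each fixed time the functions $F^1_\theta$ are almost orthogonal on squares of side $S$. Summing over the occupied boxes gives
\[
\int_{\bigcup\mc Q}|F^1_\alpha|^2\lesssim\rho^CS^2\sum_{\text{type }1}c_T^2P(T)+\Neg .
\]

For type $2$, put $u_\theta=\sum c_T^2n(T)^{-1/2}W_T$, summed over the tiles of type $2$ in $\T(\theta)$. Omit $\theta$ if this sum vanishes. Let $\Sigma=\sum_{\text{type }2}c_T^2n(T)^{1/2}$. Then
\[
\int_{\bigcup\mc Q}(u_\alpha+u_{\alpha'})\lesssim\Sigma .
\]
By H\"older's inequality, $|F^2_\theta|^4\lesssim\sum c_T^4W_T^3$. Therefore $\mc E(\alpha\cup\alpha')\lesssim S^4\Sigma$. The Cauchy--Schwarz inequality and Proposition \ref{bil} now give
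\[
\int_{\bigcup\mc Q}|F^2_\alpha F^2_{\alpha'}|\lesssim S^{C\ep}S^2\Sigma .
\]
In both cases the tile $T$ carries the factor $S^2c_T^2\min(P(T),n(T)^{1/2})$. We conclude by \eqref{wT} and \eqref{cT}.
\end{proof}

\subsection{Iteration}

From now on $\phi$, $f$ and $X$ are as in Theorem \ref{poly}, and $R$ is large. We normalize $\|f\|_\infty=1$. We may assume that $\|f\|_2\ge R^{-10}$ and $\int_X|E_\phi f|^2\ge R^{-100}$, since otherwise the theorem is trivial. We write $A\lessapprox B$ for $A\lesssim R^{C\eta}B$, where $C$ may depend on $\ep$ and $d$ but not on $\eta$. The letter $F$ now denotes a centered ellipse.

\begin{prop}\label{tree}
For every sufficiently small $\eta>0$ there exist the following objects.
\begin{itemize}
\item A number $K>0$, and nondecreasing functions $P,N\ge1$ on $[0,1]$ with $P(y)/P(y')\lessapprox R^{y-y'}$ for $y'\le y$.
\item Functions $b\le a\lesssim1$ on $[0,1]$ with $1\lessapprox R^ya(y)b(y)\lessapprox1$.
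\item A finite set $\T$ with a probability measure $\pi$. For each $T\in\T$, a probability measure $\mu_T$ on the centers of the cubes of $X$, a point $\xi_T$, and flat ellipses $\tau_T(y)\subset C\D$ with semiaxes $\simeq a(y),b(y)$. They satisfy $\xi_T\in C\tau_T(y)$, and $\tau_T(y)\subset C\tau_T(y')$ for $y'\le y$.
\end{itemize}
Put $U_T=-\nabla\phi(\xi_T)$. Let $\sigma_T(y)$ have the axes of $\sigma_{\tau_T(y)}$ and semiaxes $a(y),b(y)$. Let
\[
\Pi_T(y)=\{(x,t):|t|\le R^y,\ x-tU_T\in R^y\sigma_T(y)\}.
\]
Then the following hold.
\begin{enumerate}
\item The support of $\mu_T$ is covered by $\lessapprox N(1)/N(y)$ translates of $\Pi_T(y)$.
\item For $y'\le y$, every $z$, and every interval $I$ of length $R^{y'}$,
\[
\mu_T\big((z+\Pi_T(y))\cap\{t\in I\}\big)\lessapprox\frac{N(y)}{N(1)}\cdot\frac{P(y')}{P(y)} .
\]
\item $\pi\{T:\sigma_T(1)\subset F,\ U_T\in u+F\}\lesssim K|F|$ for all $F$ and $u$.
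\item For every partition of $[0,1]$ into intervals $J=[y',y]$,
\[
\int_X|E_\phi f|^2\lesssim R^{C\ep}K^{-1/3}\|f\|_2^{4/3}\prod_Jw_J,\qquad w_J=\min\Big(\frac{P(y)}{P(y')},\Big(\frac{N(y)}{N(y')}\Big)^{1/2}\Big).
\]
\end{enumerate}
\end{prop}

\begin{proof}
Start with $\tau_0=\D$, and let $\mc Q(\tau_0)$ be the set of cubes of $X$. Suppose that we have a family of flat ellipses $\tau_{j-1}$, with sets of tiles $\mc Q(\tau_{j-1})$. Each phase $\phi_{\tau_{j-1}}$ satisfies the assumptions of Section \ref{sec:pairs}. Indeed, its gradient is injective and has Jacobian $\simeq1$ on a large disc, by \eqref{phi2}. The rescaling \eqref{rescale} maps tiles to tiles and multiplies all masses by the same factor. So Proposition \ref{step} applies to each $\tau_{j-1}$, and it produces flat ellipses $\tau_j\subset C\tau_{j-1}$.

Pigeonhole the kind of $\tau_j$ (a disc $\theta$ or a member of $\mc N$) and the dyadic sizes of its semiaxes, so that $r_{\tau_j}\simeq r_j$. Pigeonhole also the pair $(P_j,D_j)$ that attains $w(T)$. Let $\mc Q(\tau_j)$ be the set of tiles retained.

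We have $H\lesssim r_j/r_{j-1}\lesssim S^2$. Stop at the first $n$ with $r_n\ge R$. Then $n=O(\eta^{-1}\ep^{-3})$, so the constants remain bounded. Discs are used $O(1/\eta)$ times. Let $\T$ be the disjoint union of the sets $\mc Q(\tau_n)$, and let $\mathfrak m=\sum_{T\in\T}\mathfrak m(T)$. We have shown that
\begin{equation}\label{iter}
\int_X|E_\phi f|^2\lesssim\rho^CR^{C\ep}\,\mathfrak m\prod_{j=1}^n\min\big(P_j,(P_jD_j)^{1/2}\big).
\end{equation}
Choose $\delta$ so small that every power of $\rho$ in this proof is at most $R^\eta$.

Let $j(y)$ be the first $j$ with $r_j\ge R^y$. For $T\in\mc Q(\tau_n)$, let $\xi_T$ be the center of $\tau_n$, and let $\tau_T(y)$ be the ancestor $\tau_{j(y)}$. Put
\[
P(y)=\prod_{j\le j(y)}P_j,\qquad N(y)=\prod_{j\le j(y)}P_jD_j,\qquad \pi(T)=\mathfrak m(T)/\mathfrak m .
\]
The bound for $P(y)/P(y')$ follows from $P_j\lesssim\rho\,r_j/r_{j-1}$.

For each tile in $\mc Q(\tau_j)$, choose $P_j$ layers of $\T(\tau_{j-1})$, and in each of them $D_j$ tiles of $\mc Q(\tau_{j-1})$ inside its $\rho$-dilate. This defines a tree under each $T\in\T$. Let $\mu_T$ be the distribution of the center of a uniformly chosen leaf.

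There are $N(1)/N(y)$ nodes at level $j(y)$, and the leaves under a node lie in its $\rho^C$-dilate. This gives (1). A node is a sequence of tiles. By \eqref{nest}, if its leaves meet $z+\Pi_T(y)$, there are at most $\rho^C$ choices for each of these tiles. So at most $\rho^C$ nodes of level $j(y)$ are involved in (2). Below such a node, the condition $t\in I$ leaves at most $\rho^C$ choices for the sequence of layers down to level $j(y')$. Each sequence has probability at most $P(y')/P(y)$. This gives (2).

The tiles of $\mc Q(\tau_n)$ lie in at most $\rho^C$ layers. The ellipses $2\tau_n$ overlap $(\log R)^{O(1)}$ times. Hence $\mathfrak m\lesssim\rho^C\|f\|_2^2$. For the tiles in (3) we have $-\nabla\phi(2\tau_n)\subset u+CF$. Since $|f|\le1$, their total mass is $O(\rho^C|F|)$. So (3) holds with $K=\rho^C/\mathfrak m$, and (4) follows from \eqref{iter}.
\end{proof}

\section{Proof of Theorem \ref{poly}}\label{sec:inc}

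By Proposition \ref{tree}(4), it suffices to find a partition of $[0,1]$ for which
\begin{equation}\label{goal}
\prod_Jw_J^3\lesssim R^{C\ep}K|X| .
\end{equation}
All grids of exponents $y$ used below lie in a finite grid that depends only on $\ep$ and $d$. We choose $\eta$ small in terms of this grid. After increasing $R$ by a bounded factor at the outset, we may assume that $R^y$ is a power of $2$ at every grid point.

\subsection{Geometric propagation}

For a centered ellipse $F$ with semiaxes $L\ge w$, put $W(F)=L^{1+\kappa}w^{1-\kappa}$. The following is \cite[Theorem 2.2]{O1}, in the uniform form explained in \cite[Section 2.2]{O1} and \cite[Section 2.1]{Te}.

\begin{thm}[OpenAI]\label{geo}
Let $0<\kappa<1/10$, $0<s\le1$ and $q<1+2s-10\kappa$. There is $\ep_0>0$ such that the following holds for all $D\ge1$ and $\gamma>0$, and all sufficiently large dyadic $M$.

Let a random label determine $U,V\in\D$, and let $t\in[0,1)$ be a random time. Assume that, conditionally on the label, for $1\le2^j\le M$, at most $M^{\ep_0}2^{sj}$ dyadic intervals of length $2^{-j}$ have positive probability, and each has probability at most $M^{\ep_0}2^{-sj}$. Assume also that
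\[
\Pr(U\in u+F,\ V\in v+F)\le K_0W(F)\qquad(M^{-D}\le w\le L\le1)
\]
for all $u,v$. Then there is a measure $\nu$, dominated by the joint law and of mass at least $M^{-\gamma}$, such that
\[
\nu(t\in I,\ U\in u+F,\ V+t_IU\in v+M^{-1}F)\le M^{-q}K_0W(F)
\]
for all $u,v$, all dyadic $I$ of length $1/M$, and all $F$ with $M^{1-D}\le w\le L\le1$.
\end{thm}

We take $\kappa=\ep$. Covering $[\ep/2,1]$ by finitely many short intervals, we find one value $\ep_0=\ep_0(\ep)$ that works for all $s\in[\ep/2,1]$ with $q=1+2s-12\ep$. Note that $|F|\lesssim W(F)$, and
\begin{equation}\label{W}
W(F')/W(F)\lesssim(|F'|/|F|)^{1+\ep}\qquad\text{if }F\subset CF'.
\end{equation}

We need a version for less regular times. We use the following elementary fact twice.

\begin{lem}\label{mart}
Let $p$ be a nondecreasing $2$-Lipschitz function on $[0,1]$, and let $B\ge2$ be an integer. Let $p_g'$ be the average of $p'$ on the $B$-adic intervals of generation $g$. For every $g_0$ there is $g<g_0$ with $\int_0^1|p'_{g+1}-p'_g|\le2g_0^{-1/2}$.
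\end{lem}

\begin{proof}
The differences are orthogonal, and $\|p'\|_2\le2$.
\end{proof}

Say that a measure has \emph{branching} $B_1,\dots,B_k$ along nested partitions $\mc G_0,\dots,\mc G_k$ if each atom of $\mc G_{i-1}$ contains at most $B_i$ atoms of $\mc G_i$ of positive mass, and each of these carries a fraction $O(1/B_i)$ of its mass. For continuous labels this is understood conditionally on the label. For a measure $\nu$ on which $U,V,t$ are defined, put
\[
\Capa_r(\nu)=\sup\frac{\nu(t\in I,\ U\in u+F,\ V+t_IU\in v+rF)}{W(F)} .
\]
The supremum is over $u,v$, dyadic $I$ of length $r$, and $F$ with $rF\supset R^{-1}\D$. Clearly $\Capa_{r'}\lesssim\Capa_r$ for $r'\le r$.

\begin{lem}\label{prop}
There is an integer $N_0=N_0(\ep)$ with the following property. Let $M$ be a fixed positive power of $R$ with $M\le r\le R$, where $r$ and $M^{1/N_0}$ are dyadic. Let a label determine $U,V=O(R^{C})$ and the dyadic interval of length $r$ that contains $t\in[0,R)$. Let $\nu_0$ have branching $B_i\le M^{1/N_0}$, $1\le i\le N_0$, along the partitions given by the label and the dyadic intervals of length $rM^{-i/N_0}$. Let $\beta$ be the proportion of the indices with $B_i<M^{\ep/N_0}$.

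If $\eta$ is small, then every $\nu\le\nu_0$ with $|\nu|\gtrapprox|\nu_0|$ dominates a measure $\nu'$ with $|\nu'|\gtrapprox|\nu_0|$ and
\[
\Capa_{r/M}(\nu')\lessapprox M^{-1+C\ep+C\beta}(B_1\cdots B_{N_0})^{-2}\Capa_r(\nu).
\]
\end{lem}

\begin{proof}
Take integers $B\ge4/\ep_0$ and $g_0\ge(8/\ep\ep_0)^2$, and put $N_0=B^{g_0}$. Apply Lemma \ref{mart} to the piecewise linear function with $p(i/N_0)=\log_M(B_1\cdots B_i)$. Call the intervals of generation $g$ \emph{blocks}. A block is \emph{good} if its slope $s$ is at least $\ep/2$ and the average of $|p'_{g+1}-s|$ on it is at most $\ep_0/4$. The other blocks have total length at most $\ep+2\beta$.

We treat the blocks in order. A block passes from a time scale $r_1$ to $r_1/M_1$. If it is not good, we use the monotonicity of $\Capa$. This loses at most $M_1^3$ against the claimed bound.

If the block is good, add the time interval of length $r_1$ to the label. Let $\nu$ denote the current measure. Discard the labels on which $\nu$ has less than $|\nu|/2|\nu_0|$ times the mass of $\nu_0$. This keeps half of $\nu$. On the remaining labels, conditional probabilities for $\nu$ are $\lessapprox$ those for $\nu_0$. So the time hypothesis of Theorem \ref{geo} holds with exponent $s$ and error $R^{C\eta}M_1^{\ep_0/4+1/B}\le M_1^{\ep_0}$.

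Apply Theorem \ref{geo}, with $\gamma=\eta$, separately in each interval $I$ of length $r_1$. Use the time $(t-t_I)/r_1$ and the vectors $U/R_0$ and $(V+t_IU)/(r_1R_0)$, where $R_0=M_1^D/(Rr_1)$. Here $D$ is fixed and so large that all velocities and positions are much smaller than $R_0$. The lower bounds for $w$ then become those in the definition of $\Capa$. Ellipses larger than $R_0$ can be truncated. We obtain a submeasure of mass $\gtrapprox|\nu_0|$, and the capacity is multiplied by $O(M_1^{-1-2s+12\ep})$. Multiplying over the blocks proves the lemma.
\end{proof}

\subsection{Thickened planks}

Let $n_1=\lceil(d+2)/\ep\rceil$. Apply Lemma \ref{mart} with $B=n_1N_0$ and $g_0=\lceil\ep^{-4}\rceil$ to $\log_RP(y)$, interpolated linearly on the grid $B^{-g_0}\Z$. This function is $2$-Lipschitz if $\eta$ is small.

Call the intervals of generation $g$ \emph{stretches}. They form the partition for which we prove \eqref{goal}. Divide each stretch into $n_1$ equal \emph{phases}, and each phase into $N_0$ equal \emph{fine intervals}. A stretch is \emph{rich} if its slope is at least $3\ep$. By the choice of $g$,
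\begin{equation}\label{rich}
\text{the fine intervals of slope $<2\ep$ in rich stretches have total length $\le2\ep$.}
\end{equation}
If $\ell$ is the length of a stretch, put
\[
\Lambda=R^{\ep\ell},\qquad M=R^{\ell/n_1},\qquad\text{so that}\quad M^{d+2}\le\Lambda\le R^\ep .
\]

Let $\ts_T(y)$ be the ellipse with the axes of $\sigma_T(y)$ and with semiaxes $a(y)$ and $\min(a(y),\Lambda b(y))$. It is comparable to $\Lambda\sigma_T(y)\cap a(y)\D$. So \eqref{nest} gives
\begin{equation}\label{nest2}
\ts_T(y)\subset C\ts_T(y'),\qquad R^{y'}\ts_T(y')\subset R^{C\eta}R^y\ts_T(y)\qquad(y'\le y).
\end{equation}
The number $\mathfrak e(y)=R^y|\ts_T(y)|$ does not depend on $T$, and $1\lessapprox\mathfrak e(y)\lessapprox\Lambda$.

The purpose of the thickening is the following lemma.

\begin{lem}\label{classes}
Fix $y$, $1\le\lambda\le M$, $F$ and $u$. The $T$ with $U_T\in u+F+\ts_T(y)$ split into $O(\log R)$ classes. In each class the sets $F+\lambda\ts_T(y)$ are comparable to a single ellipse.
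\end{lem}

\begin{proof}
We omit $y$. We may assume that $a\ge\Lambda b$, since otherwise $\ts_T$ is a disc. Let $L$ be the major semiaxis of $F$. If $L\ge\lambda a$, then $F+\lambda\ts_T$ is comparable to a rectangle of length $L$ with the axes of $F$. There are $O(\log R)$ dyadic possibilities for its width.

Suppose that $L<\lambda a$. Then $F+\lambda\ts_T$ is comparable to a $\lambda a\times w$ rectangle with the axes of $\sigma_T$, where $w\ge\lambda\Lambda b$. Let $n$ be the long direction of $\tau_T$, which is the short direction of $\sigma_T$. Since $\phi_{\tau_T}$ is a polynomial with bounded coefficients,
\begin{equation}\label{axis}
|\partial_n^2\phi(\xi_T+sn)|\lesssim\lambda^db/a\qquad(|s|\lesssim\lambda a).
\end{equation}
The right side is $O(M^{-2})$. By \eqref{phi2}, $n$ is close to a coordinate axis, and $|\partial_n\partial_{n^\perp}\phi|\simeq1$. Classify $T$ by this axis and by the dyadic size of $w$.

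Let $T,T'$ be in the same class, and let $\gamma$ be the angle between $n$ and $n'$. We must show that $\gamma\lesssim w/(\lambda a)$. The vector $U_{T'}-U_T$ lies in $2F+\ts_T+\ts_{T'}$. So its component along $n^\perp$ is $O(\lambda a)$, and its component along $n$ is $O(w+a\gamma)$.

Choose $|s|\lesssim\lambda a$ so that $\xi=\xi_T+sn$ satisfies $\partial_{n^\perp}\phi(\xi)=\partial_{n^\perp}\phi(\xi_{T'})$. By \eqref{axis},
\[
|\partial_n\phi(\xi)-\partial_n\phi(\xi_T)|\lesssim\lambda^{d+1}b\le w .
\]
Since $\nabla\phi$ is bi-Lipschitz, $|\xi-\xi_{T'}|\lesssim w+a\gamma$. Both $n$ and $n'$ are close to the same coordinate axis. So \eqref{phi2} and \eqref{axis} give
\[
\gamma\lesssim|\partial_n^2\phi(\xi_{T'})|+|\partial_{n'}^2\phi(\xi_{T'})|\lesssim\lambda^db/a+R^{-\ep}(w+a\gamma).
\]
The term containing $\gamma$ is absorbed. The other two terms are $O(w/(\lambda a))$, because $\lambda^d\le\Lambda$ and $\lambda a\lesssim R^\ep$.
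\end{proof}

\subsection{Branching}

Let $\mu$ be the probability measure $\pi(T)\mu_T(z)$ on pairs $(T,z)$. For each $T$ and each endpoint $y$ of a phase, tile $\R^2$ by translates of a rectangle comparable to $R^y\ts_T(y)$. The \emph{cell} of $(T,z)$ at $y$ is the rectangle that contains $x-tU_T$.

We define nested partitions by recording more and more data. First record $T$ and the cell at $y=1$. Then go through the phases $[y',y]$ from the top down. In each phase, first record the dyadic intervals of lengths $R^yM^{-i/N_0}$ that contain $t$, for $i=1,\dots,N_0$ in turn. Then record the cell at $y'$.

There is a restriction $\mu'$ of $\mu$, with $|\mu'|\gtrapprox1$, that has branching along these partitions. To construct it, work from the finest partition upward. In each atom keep the heaviest dyadic class of sub-atoms of comparable mass. Then pigeonhole the number of these sub-atoms, deleting whole atoms. Each step loses a power of $\log R$ and does not affect the earlier steps.

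Denote by $B_J$ the branching number of the time step belonging to a fine interval $J$. Denote by $B^*_\Phi$ that of the cell step at the end of a phase $\Phi$.

\begin{lem}\label{branch}
For a fine interval $J=[y',y]$ we have $B_J\gtrapprox P(y)/P(y')$. For a stretch $[y',y]$ we have
\[
\prod_{J\subset[y',y]}B_J\prod_{\Phi\subset[y',y]}B^*_\Phi\gtrapprox\Lambda^{-1}N(y)/N(y').
\]
\end{lem}

\begin{proof}
Fix $T$. By Proposition \ref{tree}(1), the support of $\mu_T$ is covered by $\lessapprox N(1)/N(y)$ translates of $\Pi_T(y)$. By \eqref{nest2}, each translate meets $\lessapprox1$ atoms of the partition reached at $y$.

In the first case, the support of $\mu'$ in such a translate lies over $\lessapprox B_J$ time intervals of length $R^{y'}$. Proposition \ref{tree}(2) gives $|\mu'|\lessapprox B_JP(y')/P(y)$.

In the second case, let $B_*$ be the product in the statement. The support of $\mu'$ in a translate meets $\lessapprox B_*$ atoms of the partition reached at $y'$. Each of them is covered by $O(\Lambda)$ translates of $\Pi_T(y')$. By Proposition \ref{tree}(2), these translates have $\mu_T$-measure $\lessapprox N(y')/N(1)$. Hence $|\mu'|\lessapprox B_*\Lambda N(y')/N(y)$.
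\end{proof}

\subsection{One phase}

For $\nu\le\mu'$ define
\[
\mc K_y(\nu)=\sup\frac{\nu\big(t\in I,\ \ts_T(y)\subset F,\ U_T\in u+F,\ x-(t-t_I)U_T\in v+R^yF\big)}{W(F)},
\]
where the supremum is over $F,u,v$ and dyadic $I$ of length $R^y$. We call the event in the numerator a \emph{test}. By \eqref{nest2} and Proposition \ref{tree}(3),
\begin{equation}\label{triv}
\mc K_{y'}(\nu)\lesssim\mc K_y(\nu)\quad(y'\le y),\qquad \mc K_1(\nu)\lesssim K,\qquad |\nu|\lesssim|X|\,\mc K_0(\nu).
\end{equation}
For the last inequality, note that all pairs with a given $z$ lie in one test with $F=C\D$.

\begin{lem}\label{phase}
Let $\Phi=[y',y]$ be a phase, and put $B_\Phi=\prod_{J\subset\Phi}B_J$. Let $\beta$ be the proportion of its fine intervals with $B_J<M^{\ep/N_0}$. Every $\nu\le\mu'$ with $|\nu|\gtrapprox1$ dominates a measure $\nu'$ with $|\nu'|\gtrapprox1$ and
\[
\mc K_{y'}(\nu')\lessapprox M^{C\ep+C\beta}\,\frac{\mathfrak e(y)}{\mathfrak e(y')}\cdot\frac{\mc K_y(\nu)}{B_\Phi^2B^*_\Phi}.
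\]
\end{lem}

\begin{proof}
Write $r=R^y$, $r'=r/M$ and $\ts_T=\ts_T(y)=A_T\D$.

\emph{Step 1: random lines.} An atom of the partition at $y$ determines $T$, a time interval $I$, and a cell with center $x_0$. Choose $\zeta_1,\zeta_2\in\D$ uniformly and independently of everything else. Define $U$ and $V$ by
\[
U=U_T+A_T\zeta_1,\qquad V+t_IU=x_0+t_IU_T+rA_T\zeta_2 .
\]
The label consists of the atom and $(\zeta_1,\zeta_2)$. Let $\bar\nu$ be the resulting extension of $\nu$. We claim that
\begin{equation}\label{smear}
\Capa_r(\bar\nu)\lessapprox\mc K_y(\nu).
\end{equation}

Given $(T,z)$, the probability that $U\in u+F$ and $V+t_IU\in v+rF$ is at most
\[
\big(|F\cap\ts_T|/|\ts_T|\big)^2\simeq\big(|F|/|F+\ts_T|\big)^2 .
\]
It is zero unless $U_T\in u+F+\ts_T$ and $x-(t-t_I)U_T\in v+Cr(F+\ts_T)$. Apply Lemma \ref{classes} with $\lambda=1$. A class with ellipse $F'$ contributes
\[
\lesssim(|F|/|F'|)^2W(F')\mc K_y(\nu)\lesssim W(F)\mc K_y(\nu),
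\]
by \eqref{W}. This proves \eqref{smear}.

\emph{Step 2: refining the time.} Apply Lemma \ref{prop} to $\bar\nu$, with $\nu_0$ the extension of $\mu'$. Integrate out $\zeta_1,\zeta_2$ to obtain $\nu_1\le\nu$ with $|\nu_1|\gtrapprox1$.

Let $t\in I'$, where $I'\subset I$ has length $r'$. For all $\zeta_1,\zeta_2$, the point $V+t_{I'}U$ differs from $x-(t-t_{I'})U_T$ by an element of $Cr\ts_T=Cr'M\ts_T$. Therefore
\begin{multline}\label{fat}
\nu_1\big(t\in I',\ M\ts_T\subset F,\ U_T\in u+F,\ x-(t-t_{I'})U_T\in v+r'F\big)\\
\lessapprox M^{-1+C\ep+C\beta}B_\Phi^{-2}\mc K_y(\nu)W(F).
\end{multline}

\emph{Step 3: refining the position.} Consider the atoms $\mc A$ of the partition just before the cell at $y'$ is recorded. Discard those with $\nu_1(\mc A)<\frac12|\nu_1|\mu'(\mc A)$, and call the rest of the measure $\nu'$. In a remaining atom, each cell at $y'$ has $\nu'$-mass $\lessapprox\nu'(\mc A)/B^*_\Phi$.

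Fix a test $(I',F,u,v)$ for $\mc K_{y'}$, and an atom $\mc A$ that meets it. Then $\ts_T(y')\subset F$. Put $F_T=F+M\ts_T$. By \eqref{nest2}, the cells at $y'$ that occur in both $\mc A$ and the test lie in a translate of $Cr'F$ and in a translate of $R^{C\eta}r'M\ts_T$. So their number is
\[
\lessapprox\frac{|F\cap M\ts_T|}{|\ts_T(y')|}\simeq M\,\frac{\mathfrak e(y)}{\mathfrak e(y')}\cdot\frac{|F|}{|F_T|}.
\]

Apply Lemma \ref{classes} with $\lambda=M$. Consider a class with ellipse $F'$. Each of its atoms lies entirely in the event of \eqref{fat} for $CF'$. Since $F'\subset CMF$, \eqref{W} gives
\[
W(F')|F|/|F'|\lesssim M^{2\ep}W(F).
\]
The $\nu'$-mass of the test in this class is bounded by the number of cells, times $1/B^*_\Phi$, times the right side of \eqref{fat} for $CF'$. The factors $M$ and $M^{-1}$ cancel. Summing over the classes proves the lemma.
\end{proof}

\subsection{Conclusion}

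Start with $\nu=\mu'$, and go through the stretches $J=[y',y]$ from the top down.

If $J$ is not rich, then $w_J^3\le R^{9\ep\ell}$. We keep $\nu$ and use the first inequality in \eqref{triv}.

If $J$ is rich, we apply Lemma \ref{phase} to each of its phases. The ratios of $\mathfrak e$ telescope to a factor $\lessapprox\Lambda$. By Lemma \ref{branch},
\[
\prod_{\Phi\subset J}B_\Phi^2B^*_\Phi\gtrapprox\Lambda^{-1}\frac{P(y)}{P(y')}\cdot\frac{N(y)}{N(y')}\ge\Lambda^{-1}w_J^3 .
\]
Also by Lemma \ref{branch}, a fine interval of slope at least $2\ep$ has branching number at least $M^{\ep/N_0}$ when $\eta$ is small. So by \eqref{rich}, the product of the factors $M^{C\beta}$ over all rich stretches is at most $R^{C\ep}$. The product of the factors $\Lambda^2$ is at most $R^{2\ep}$.

We end with a measure $\nu$ such that $|\nu|\gtrapprox1$ and
\[
\mc K_0(\nu)\lessapprox R^{C\ep}K\prod_Jw_J^{-3}.
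\]
Choose $\eta$ so small that the factors hidden in $\lessapprox$ are $O(R^\ep)$. The last inequality in \eqref{triv} now gives \eqref{goal}. This proves Theorem \ref{poly}, and with it Proposition \ref{level} and Theorem \ref{main}. \qed

\section{The scaling line}\label{sec:end}

In this section we prove Theorem \ref{end}. Either of its hypotheses implies that, for some $d$,
\begin{equation}\label{noeth}
|\partial_n^kh(\xi)|\le C_k\sum_{j=2}^d|\partial_n^jh(\xi)|\qquad(k\ge2,\ |n|=1)
\end{equation}
on a neighborhood of $[-1,1]^2$. For finite type this follows from compactness. For analytic $h$, write $n=(\cos s,\sin s)$. The ring of functions that are real analytic near a compact box in $(\xi,s)$ is Noetherian, by a theorem of Frisch \cite{Fr}. So the ideal generated by the functions $\partial_n^jh$, $j\ge2$, is generated by finitely many of them, which gives \eqref{noeth}.

After a finite partition and an affine change of variables, we may assume that $f$ is supported in $\D$. We may also assume that on a large fixed disc \eqref{noeth} holds and $|D^2(h-\xi_1\xi_2)|\le1/100$.

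Fix $\Omega\subset\D$ of measure $A>0$, and $|f|\le1_\Omega$. We will prove that for every $\ep>0$,
\begin{equation}\label{rwt}
|\{|E_hf|>\lambda A\}|\lesssim\lambda^{-3-\ep}A^{-2}\qquad(0<\lambda<1/2).
\end{equation}
Since $|E_hf|\le A$, this gives $\|E_hf\|_p^p\lesssim A^{p-2}$ for every $p>3$. That is the restricted estimate on the line $p=2q'$, and real interpolation then gives Theorem \ref{end}.

\subsection{Flat rectangles}

For $0<a\lesssim1$ put
\[
\mu(\xi,n,a)=\max_{2\le j\le d}a^{j-2}|\partial_n^jh(\xi)| .
\]
By \eqref{noeth} and Gronwall's inequality, $|\partial_n^kh(\xi+sn)|\lesssim_ka^{2-d}\mu(\xi,n,a)$ for $|s|\lesssim a$. With Taylor's formula for $k<d$, this gives
\begin{equation}\label{line}
a^{k-2}|\partial_n^kh(\xi+sn)|\lesssim_k\mu(\xi,n,a)\qquad(k\ge2,\ |s|\lesssim a).
\end{equation}

A rectangle $\tau$ with center $\xi$, long direction $n$ and half-sides $a\ge b$ is now called \emph{flat} if $\mu(\xi,n,a)\lesssim b/a$. We define $h_\tau$, $r_\tau$, $U_\tau$, $\sigma_\tau$ and $\Pi_\tau$ as in Section \ref{sec:pairs}. By \eqref{line}, every derivative of $h_\tau$ is bounded, uniformly over flat $\tau$. So Proposition \ref{level} applies to $h_\tau$ with a uniform constant.

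We also have, for $|v|\le a$,
\begin{equation}\label{trans}
|v\cdot n^\perp|\lesssim|\partial_nh(\xi+v)-\partial_nh(\xi)|+a\,\mu(\xi,n,a).
\end{equation}
This is trivial if $\mu(\xi,n,a)\ge1/10$. Otherwise $n$ is close to a coordinate axis, so $|\partial_n\partial_{n^\perp}h|\simeq1$. Then \eqref{trans} follows from \eqref{line}, by moving first along $n$ and then along $n^\perp$.

\subsection{Large level sets}

Write $\Delta_uh(\xi)=h(\xi+u)-h(\xi)$. For $\Omega'\subset\Omega$, let $\mc P(\Omega')$ be the measure of the set of $(\xi,u,v)$ such that
\[
\xi,\ \xi+u,\ \xi+v,\ \xi+u+v\in\Omega'\qquad\text{and}\qquad|\Delta_u\Delta_vh(\xi)|\le A .
\]

\begin{lem}\label{energy}
Let $|g|\le1_{\Omega'}$ and $0<\gamma<1$. If $|\{|E_hg|>\gamma A\}|\ge\gamma A^{-2}$, then $\mc P(\Omega')\gtrsim\gamma^{12}A^3$.
\end{lem}

\begin{proof}
Take a subset $X$ of the level set with $|X|=\gamma A^{-2}$. By duality there is $|G|\le1_X$ with $\|\chi E_h^*G\|_2^2\ge\gamma^2A|X|^2$.

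Split time into intervals $I$ of length $r=C\gamma^{-2}/A$, and let $X_I$ be the part of $X$ over $I$. Use the Tomas--Stein theorem for equal or adjacent intervals, and the decay $|t|^{-1}$ of the kernel for the other pairs. This gives
\[
\gamma^2A|X|^2\lesssim\sum_I|X_I|^{3/2}+|X|^2/r .
\]
The last term is absorbed. So $|X_I|\gtrsim\gamma^6A^{-2}$ for some $I$, and hence
\[
\int_{\R^2\times I}|E_hg|^4\gtrsim\gamma^{10}A^2 .
\]
Majorize $1_I$ by a function whose Fourier transform is $O(r)$ and is supported in $[-1/r,1/r]$. Expanding the fourth power, we see that the integral is $O(r\mc P(\Omega'))$.
\end{proof}

\begin{lem}\label{inverse}
Let $0<\lambda<1/2$. There are disjoint sets $\Omega_1,\dots,\Omega_N\subset\Omega$, with $N\lesssim\lambda^{-C}$, and flat rectangles $\tau_i\supset\Omega_i$, with $\lambda^CA\lesssim|\tau_i|\lesssim\lambda^{-C}A$, such that $f_0=f-\sum_if1_{\Omega_i}$ satisfies
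\[
|\{|E_hf_0|>\lambda A/2\}|\lesssim A^{-2}.
\]
\end{lem}

\begin{proof}
Let $\Gamma(\xi,v)=\{\xi+u:|u|\le|v|,\ |\Delta_u\Delta_vh(\xi)|\le A\}$. By the symmetry between $u$ and $v$,
\[
\mc P(\Omega')\le2A^2\sup_{\xi,\,\xi+v\in\D}|\Omega'\cap\Gamma(\xi,v)| .
\]
Remove from $\Omega$, one at a time, its intersections with sets $\Gamma$, for as long as they have measure at least $c\lambda^{12}A$. This takes $O(\lambda^{-12})$ steps. By Lemma \ref{energy}, the extension of the remaining part of $f$ exceeds $\lambda A/4$ on a set of measure at most $A^{-2}$.

We claim that, for large $\Lambda$, each set $\Omega\cap\Gamma$ splits into $O(1)$ parts of two kinds. A part of the first kind lies in a flat rectangle of area $O(\Lambda A)$. A part of the second kind has $\mc P\lesssim\Lambda^{-c}A^3$.

The claim implies the lemma. Take $\gamma=c\lambda^{13}$ and $\Lambda=\gamma^{-C}$. By Lemma \ref{energy}, the extension of a part of the second kind is at most $\gamma A$ outside a set of measure $\gamma A^{-2}$. The same bound holds everywhere for a part in a rectangle of area at most $\gamma A$. We put all these parts into $f_0$.

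To prove the claim, let $a=|v|$ and $b=A/a$. If $b\gtrsim a$, then $\Gamma$ lies in a square of area $O(A)$, and squares are flat. So assume that $b\ll a$. The gradient of $a^{-1}\Delta_vh$ is within $1/100$ of a fixed unit vector. Hence $\Gamma$ lies within $O(b)$ of a piece, of length $O(a)$, of a level curve of $\Delta_vh$. Split this piece into $O(1)$ arcs of length $ca$.

Let $\xi_0$ be the center of an arc, and let $n$ be its tangent direction there. Put
\[
w=\min\big(a,\max(a\mu(\xi_0,n,a),b)\big).
\]
The rectangle $\tau$ with center $\xi_0$, direction $n$ and half-sides $a,w$ is flat. Since $\partial_nh(\xi_0+v)=\partial_nh(\xi_0)$, \eqref{trans} gives $|v\cdot n^\perp|\lesssim w$.

In the coordinates $\zeta$ of $\tau$, the curve is therefore a level set of $\Delta_{\tilde v}h_\tau$, with $|\tilde v|\lesssim1$. This function has bounded derivatives. Its gradient at the origin is vertical and has length $\simeq1$. If $c$ is small, the arc is thus part of a graph $\zeta_2=Y_1(\zeta_1)$, $|\zeta_1|\le2c$, where $Y_1$ has bounded derivatives and $Y_1(0)=Y_1'(0)=0$. The corresponding part of $\Gamma$ lies within $O(\beta)$ of this graph, where $\beta=b/w$.

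If $w\le\Lambda b$, this part lies in $C\tau$ and is of the first kind. Suppose that $w>\Lambda b$. Then $\max_{2\le j\le d}|\partial_1^jh_\tau(0)|\simeq1$. Put $Y_2(s)=h_\tau(s,Y_1(s))$. If the derivatives of $Y_1$ at $0$ up to order $d$ are all small, then $Y_2^{(j)}(0)$ is close to $\partial_1^jh_\tau(0)$. So one of $Y_1,Y_2$, which we call $Y$, has $|Y^{(j)}|\gtrsim1$ on $[-2c,2c]$ for some $2\le j\le d$. Here we decrease $c$ if necessary.

A parallelogram counted in $\mc P$, written in these coordinates as $(\zeta,u',v')$, satisfies
\[
|\Delta_{u_1'}\Delta_{v_1'}Y(\zeta_1)|\lesssim\beta .
\]
The derivative of order $j-2$ in $\zeta_1$ of this difference has size $\gtrsim|u_1'v_1'|$. The set $|u'_1v'_1|\le\beta^{1/2}$ has measure $O(\beta^{1/3})$. Outside it we apply the standard sublevel set estimate. Hence the triples $(\zeta_1,u_1',v_1')$ form a set of measure $O(\beta^{c'})$ for some $c'>0$. It follows that
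\[
\mc P\lesssim(aw\beta)^3\beta^{c'}\le A^3\Lambda^{-c'},
\]
so the part is of the second kind.
\end{proof}

\subsection{Summing the rectangles}

Put $F_i=E_h(f1_{\Omega_i})$. Let the distance between the indices $i$ and $j$ be the logarithm of the least $\Lambda$ with $\Lambda^{-1}\Pi_{\tau_i}\subset\Pi_{\tau_j}\subset\Lambda\Pi_{\tau_i}$. This is a pseudometric.

\begin{lem}\label{metric}
Let $\Lambda\ge2$.
\begin{enumerate}
\item The sets $\Omega_j$ with $j$ within distance $\log\Lambda$ of $i$ lie in one flat rectangle of area $O(\Lambda^C|\tau_i|)$.
\item If $i$ and $j$ are at distance at least $\log\Lambda$, then $\|F_iF_j\|_2^2\lesssim\Lambda^{-1/20}\lambda^{-C}A^2$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), comparing the planks gives $\sigma_{\tau_j}\subset\Lambda^2\sigma_{\tau_i}$ and $U_{\tau_j}-U_{\tau_i}\in\Lambda^2\sigma_{\tau_i}$. Let $\xi,n,a,b$ be the data of $\tau_i$. Every $\xi'\in\Omega_j$ then satisfies
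\[
|\xi'-\xi|\le a':=C\min(\Lambda^2a,1),\qquad |\partial_nh(\xi')-\partial_nh(\xi)|\lesssim\Lambda^2b .
\]
We have $\mu(\xi,n,a')\lesssim\Lambda^{2d}b/a$. So \eqref{trans} gives $|(\xi'-\xi)\cdot n^\perp|\lesssim\Lambda^Cb$. For large $C$, the rectangle with half-sides $a'$ and $\min(a',C\Lambda^Cb)$ is flat and contains all such $\xi'$.

For (2), let $\chi_i\ge1_{\tau_i}$ be a smooth bump at the scale of $\tau_i$. By Plancherel's theorem and positivity, $\|F_iF_j\|_2\le\|E_h\chi_i\,E_h\chi_j\|_2$. Stationary phase for $h_{\tau_i}$ gives
\[
|E_h\chi_i(z)|\lesssim|\tau_i|(1+\|z\|_{\tau_i})^{-1}.
\]
By the Cauchy--Schwarz inequality, the region where $\|z\|_{\tau_i}$ or $\|z\|_{\tau_j}$ exceeds $\Lambda^{1/10}$ contributes $O(\Lambda^{-1/20}\lambda^{-C}A^2)$.

The remaining region has measure $O(\Lambda^{3/10}|\Pi_{\tau_i}\cap\Pi_{\tau_j}|)$. The two planks have volume $A^{-2}$, up to factors $\lambda^{\pm C}$. Diagonalize their John ellipsoids simultaneously. One of the three ratios of axes is $\gtrsim\Lambda$ or $\lesssim1/\Lambda$, so $|\Pi_{\tau_i}\cap\Pi_{\tau_j}|\lesssim\Lambda^{-1/2}\lambda^{-C}A^{-2}$. This proves (2).
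\end{proof}

\begin{proof}[Proof of \eqref{rwt}]
By Lemma \ref{inverse}, it remains to bound the set where $|\sum_iF_i|>\lambda A/2$. Let $\Lambda=\lambda^{-C_1}$, with $C_1$ large. Apply Lemma \ref{sparse} to the indices, with $\rho_i=3^i\log\Lambda$ and with $k$ so large that there are $O(\lambda^{-\ep})$ families. It suffices to estimate the level set of each family at height $\lambda_1A$, where $\lambda_1=c\lambda^{1+\ep}$.

Let $\mathfrak c$ range over the clusters of one family. Write $F_{\mathfrak c}$ and $\Omega_{\mathfrak c}$ for the corresponding sums and unions. Then
\[
\Big|\sum_{\mathfrak c}F_{\mathfrak c}\Big|\le\max_{\mathfrak c}|F_{\mathfrak c}|+\sum_{\mathfrak c\ne\mathfrak c'}|F_{\mathfrak c}F_{\mathfrak c'}|^{1/2}.
\]
Distinct clusters are at distance at least $\log\Lambda$. By Lemma \ref{metric}(2), if $C_1$ is large, the fourth power of the last sum has integral $O(\lambda^{10}A^2)$. Its level set at height $\lambda_1A/2$ therefore has measure $O(A^{-2})$.

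By Lemma \ref{metric}(1), each $\Omega_{\mathfrak c}$ lies in a flat rectangle of area $s\lesssim\lambda^{-C(\ep)}A$. Rescale this rectangle by \eqref{rescale}, and apply Proposition \ref{level} with a much smaller exponent $\ep'$. We get
\[
|\{|F_{\mathfrak c}|>\lambda_1A/2\}|\lesssim s^{-2}\Big(\frac{\lambda_1A}{s}\Big)^{-3-\ep'}\frac{|\Omega_{\mathfrak c}|}{s}\lesssim\lambda_1^{-3}\lambda^{-\ep}A^{-3}|\Omega_{\mathfrak c}| .
\]
The sets $\Omega_{\mathfrak c}$ are disjoint subsets of $\Omega$. Summing over the clusters and the families gives \eqref{rwt}, with $5\ep$ in place of $\ep$. This completes the proof of Theorem \ref{end}.
\end{proof}

\begin{rem}\label{rough}
Suppose that an estimate with $p=2q'$ held for every smooth surface with negative curvature. It would then hold for $h=\xi_1\xi_2+g(\xi_1)$ with a constant independent of the smooth function $g$. Indeed, such estimates are affine invariant, and a single smooth function can contain small rescaled copies of any sequence $g_1,g_2,\dots$ on disjoint intervals. We do not know whether this uniform bound holds for any $p<4$.
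\end{rem}

\end{document}
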